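\documentclass[10pt,reqno]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\z}{\zeta}
\newcommand{\om}{\omega}
\newcommand{\tom}{\widetilde\omega}
\newcommand{\La}{\Lambda}
\newcommand{\sT}{\mathsf T}
\newcommand{\sP}{\mathsf P}
\newcommand{\si}{\mathsf i}
\newcommand{\so}{\mathsf o}
\newcommand{\sz}{\mathsf z}
\newcommand{\sS}{\mathsf s}
\newcommand{\sC}{\mathsf c}
\newcommand{\sE}{\mathsf e}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\bu}{\mathbf u}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
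\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Hasselmann's law]{Long time existence and Hasselmann's law for random gravity water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textit{Abstract}. We consider three-dimensional gravity water waves of infinite depth on a large torus, with Gaussian initial data of steepness $\e$. We show that, with overwhelming probability, the solution exists up to time $\e^{-3+\delta}$. Between the times $\e^{-2-\delta}$ and $\e^{-3+\delta}$, the change of its energy spectrum is given to leading order by Hasselmann's collision integral. This establishes the onset of wave turbulence for the free surface Euler equations. The equations are quasilinear, so the expansions of wave turbulence theory lose derivatives. We remove this loss by symmetrizing the linearized system with good unknowns.

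\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{The general setting}

Let $\mathbb T=\R^2/(2\pi L\mathbb Z)^2$. An ideal irrotational fluid fills the region $\{(x,z)\in\mathbb T\times\R:z<\z(t,x)\}$. Gravity equals one and there is no surface tension. If $\psi$ is the trace of the velocity potential and $G(\z)$ is the Dirichlet--Neumann operator, the motion is governed by \cite{Zak,CS}
\begin{equation}\label{WW}
\p_t\z=G(\z)\psi,\qquad \p_t\psi=-\z-\tfrac12|\na\psi|^2+\tfrac12(1+|\na\z|^2)B^2 .
\end{equation}
The vertical and horizontal velocities at the surface are
\[
B=\frac{G(\z)\psi+\na\z\cdot\na\psi}{1+|\na\z|^2},\qquad V=\na\psi-B\na\z .
\]
We write \eqref{WW} as $\p_tU=F(U)$ with $U=(\z,\psi)$. The mean of $\z$ is zero and that of $\psi$ plays no role. We therefore identify $U$ with
\[
u=\z+i\om(D)\psi=L^{-1}\sum_{k\in\mathbb Z_L}u_ke^{ik\cdot x},\qquad \om(k)=|k|^{1/2},\qquad \mathbb Z_L=L^{-1}\mathbb Z^2\setminus\{0\}.
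\]
A random sea of steepness $\e$ and action spectrum $n\geq0$ is described by the data
\begin{equation}\label{data}
u_k(0)=\e\sqrt{2\om(k)n(k)}\,g_k,
\end{equation}
where the $g_k$ are independent standard complex Gaussian variables. Their total energy is of size $\e^2L^2$, which will be very large.

Hasselmann \cite{Has} found by a formal expansion that resonant quartets of waves change the energy spectrum according to the law
\begin{equation}\label{law}
\tfrac12\E|u_k(t)|^2\approx\e^2\om(k)\big(n(k)+\e^4t\,\mathcal C(n)(k)\big).
\end{equation}
The collision integral is
\begin{equation}\label{coll}
\begin{gathered}
\mathcal C(n)(k)=4\pi\iint\sT(k,k_1,k_2,k_3)^2\,\mathsf F\,\delta_0(\Omega)\,dk_2\,dk_3,\qquad k_1=k_2+k_3-k,\\
\mathsf F=n_2n_3(n+n_1)-nn_1(n_2+n_3),\qquad \Omega=\om+\om_1-\om_2-\om_3 .
\end{gathered}
\end{equation}
Here $n_j=n(k_j)$, $\om_j=\om(k_j)$, and $\sT$ is defined in \eqref{T} below. For fixed $k_2\neq k$, the measure $\delta_0(\Omega)dk_3$ is arc length on $\{\Omega=0\}$ divided by $|\na_{k_3}\Omega|$. Formula \eqref{law} is the origin of the kinetic equation used in ocean wave forecasting. The problem addressed here is whether it holds for the solutions of \eqref{WW}.

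For the cubic Schr\"odinger equation the corresponding question is well understood. Lukkarinen and Spohn \cite{LS} treated fluctuations at equilibrium on the lattice. The analogue of \eqref{law}, known as the onset of wave turbulence, was proved by Buckmaster, Germain, Hani and Shatah \cite{BGHS}. It was extended almost to the kinetic time in \cite{CG,DH0}, and Deng and Hani \cite{DH1,DH2} reached the kinetic time. These proofs use the semilinear character of the equation.

For water waves, the global solutions of \cite{GMS,Wu2} are small and localized, and the lifespan bounds of Zheng \cite{Zh} on large tori concern small Sobolev norms. The closest works are those of Deng, Ionescu and Pusateri \cite{DIP1,DIP2}. For a one-dimensional surface, they combine energy estimates with random expansions and construct solutions of large energy up to time $\e^{-8/3+\delta}$. In that dimension the four-wave collision integral vanishes \cite{DZ}. We know of no earlier result in which \eqref{coll} is derived from the Euler equations.

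\subsection{Derivation of the reduced system}

Put $b_k=u_k/\sqrt{2\om(k)}$. Then \eqref{WW} reads $i\p_tb_k=\p H/\p\bar b_k$, with $H=\frac1{8\pi^2}\int_{\mathbb T}(\z^2+\psi G(\z)\psi)$. Its first Taylor terms are $H_2=\sum\om(k)|b_k|^2$ and \cite{CS}
\begin{equation}\label{H34}
H_3=\frac1{8\pi^2}\int\z\big(|\na\psi|^2-(|D|\psi)^2\big),\qquad
H_4=\frac1{8\pi^2}\int\z\,|D|\psi\,\big(|D|(\z|D|\psi)+\z\Delta\psi\big).
\end{equation}
Let $\{\cdot,\chi\}$ denote differentiation along the Hamiltonian vector field of $\chi$. Define the cubic polynomial $\chi_3$ by $\{H_2,\chi_3\}=-H_3$. The part of $H_4+\frac12\{H_3,\chi_3\}$ with two factors $b$ and two factors $\bar b$ is Zakharov's Hamiltonian \cite{Zak,Kra}
\begin{equation}\label{T}
\widetilde H_4=\frac1{2L^2}\sum_{k+k_1=k_2+k_3}\sT(k,k_1,k_2,k_3)\,\bar b_k\bar b_{k_1}b_{k_2}b_{k_3}.
\end{equation}
The coefficient $\sT$ is real. It is taken symmetric in $(k,k_1)$, in $(k_2,k_3)$, and under the exchange of these two pairs. The other quartic terms are removed by a quartic polynomial $\chi_4$. Composing the time one maps of $\chi_3$ and $\chi_4$, we obtain a formal symplectic map $\Phi$ with
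\[
H\circ\Phi=H_2+\widetilde H_4+\widetilde H_5+\cdots .
\]
The mean effect of \eqref{T} is to replace $\om$ by
\begin{equation}\label{shift}
\tom=\om+\e^2\Gamma,\qquad\Gamma(k)=2L^{-2}\sum_{k'}\sT(k,k',k,k')\,n(k').
\end{equation}

\subsection{Main result}

\begin{theorem}\label{main}
Let $n\in C_c^\infty(\R^2\setminus\{0\})$ be nonnegative, $0<\delta<\frac1{10}$, $\kappa\geq20$ and $s\in\mathbb N$. There are $c,\e_0>0$ with the following property. Let
\[
0<\e<\e_0,\qquad\e^{-20}\leq L\leq\e^{-\kappa},\qquad T=\e^{-3+\delta}.
\]
Then there is an event $\mathcal G$ of probability at least $1-\exp(-\e^{-c})$ such that:
\begin{enumerate}
\item {\bf(Long time existence)} On $\mathcal G$, the problem \eqref{WW}--\eqref{data} has a unique smooth solution on $[0,T]$, and
\begin{equation}\label{main1}
\sup_{t\leq T}\|u(t)-e^{-it\tom(D)}u(0)\|_{W^{s,\infty}}\leq\e^{1+c}.
\end{equation}
\item {\bf(Hasselmann's law)} For all $k\in\mathbb Z_L$ and $t\in[0,T]$,
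\begin{equation}\label{main2}
\Big|\tfrac12\E\big[\mathbf 1_{\mathcal G}|u_k(t)|^2\big]-\e^2\om(k)\big(n(k)+\e^4t\,\mathcal C(n)(k)\big)\Big|\leq\e^{4-\delta/2}+\e^{6+c}t .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The collision term in \eqref{main2} has order $\e^6t$. This exceeds the error by a power of $\e$ when $\e^{-2-\delta}\leq t\leq\e^{-3+\delta}$.
\item Both the data and the conclusion are expressed in the physical variables. Nonresonant interactions change the physical spectrum at order $\e^4$. To see the resonant transfer one must therefore go past the time $\e^{-2}$.
\item The kinetic time is $T_{\rm kin}=\e^{-4}$, and the theorem holds almost up to $T_{\rm kin}^{3/4}$. It does not give the kinetic equation on times of order $T_{\rm kin}$.
\end{enumerate}
\end{remark}

\subsection{Main idea of the proof}

$\bullet$ {\bf The difficulty.} Each iteration of Duhamel's formula for \eqref{WW} costs derivatives, so the remainder of an expansion cannot be found by a contraction argument. The usual energy estimates have no such loss, but they allow the remainder to grow exponentially long before time $T$.

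\smallskip
$\bullet$ {\bf Idea of the proof.}

{\it 1). Symmetrization via good unknowns.} Li, Saut and Xu \cite{LSX} reach a long time scale for a Boussinesq system with a loss of derivatives. They change unknowns, in the manner of Alinhac \cite{Alin}, until the terms responsible for the loss become symmetric. They then estimate low norms in the original unknowns and the highest norm in the new ones. Section \ref{sec4} follows this plan. We start from the good unknown of \cite{Lan} and continue the symmetrization to an arbitrary order by Taylor's decoupling \cite{Tay}. The symplectic form then gives an energy which is conserved up to smoothing errors, as for the Klein--Gordon equation \cite{GW}. This controls all frequencies above a small power of $1/\e$, with no use of randomness.

{\it 2). A hierarchy of Wick moments.} The lower frequencies are treated in Section \ref{sec3} by an expansion of high order. We use Wick polynomials as in \cite{LM}, and integrate one resolvent at a time as in \cite{EY,LS,CG}. In these variables the cancellation of irregular chains found in \cite{DH1} takes place inside a single vertex. The other degenerate vertices are cut, an operation also used in \cite{DH2}. One monotone quantity, \eqref{Psi}, then shows that the expansion parameter is $\e t^{1/3}$.

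{\it 3). Polynomial losses are harmless.} The approximate solution is accurate to any power of $\e$, as in \cite{Gre}. A polynomial bound for the highest norm is therefore sufficient. We obtain it by differentiating along a frame carried by the surface particles.

\section{Preliminary}
\subsection{Definitions and notations}

We set $\La=\e^{-\delta/C_*}$, where $C_*$ is a large absolute constant. In the expressions $\La^C$ and $\La^{CN}$, the constant $C$ is absolute and small compared with $C_*$. Logarithms of $\e$ and $L$ are absorbed in $\La$. The constants in $\lesssim$ and $O(\cdot)$ may depend on $n,\delta,\kappa$, on Sobolev indices and on orders of expansion. They do not depend on $\e,L,t$. The parameter $\e$ is always taken small last.

Sobolev norms on $\mathbb T$ refer to the Lebesgue measure. Embeddings, product estimates and the pseudodifferential calculus \cite{Hor} are then uniform in $L\geq1$. A multilinear multiplier with symbol $\mu$ is a map
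\[
\mathcal B(f_1,\dots,f_j)_k=L^{1-j}\sum_{k_1+\dots+k_j=k}\mu(k_1,\dots,k_j)(f_1)_{k_1}\cdots(f_j)_{k_j}.
\]
The coefficients of a Hamiltonian of degree $j$ are taken without their factor $L^{2-j}$. For a finite family of wave vectors, $k_-$ and $k_+$ are the smallest and the largest modulus.

A \emph{polynomial field} is a trigonometric polynomial $f$ whose coefficients are polynomials of bounded degree in the $g_k,\bar g_k$. Its norm is
\[
\nn f^2=L^{-2}\sum_k\E|f_k|^2 .
\]
We give $g_k$ the momentum $k$ and $\bar g_k$ the momentum $-k$. The field is \emph{stationary} if all monomials of $f_k$ have total momentum $k$.

We use three classical facts.
\begin{itemize}
\item[(F1)] For fixed $L$, smooth data produce a unique smooth solution of \eqref{WW}. There is an absolute $d_0$ such that it can be continued as long as $\|U\|_{H^{d_0}}$ is bounded and $\fa=1+\p_tB+V\cdot\na B\geq\frac12$. See \cite{Wu1,Lan,ABZ}, and \cite{Zh} for the periodic setting.
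\item[(F2)] The derivative of $G(\z)\psi$ with respect to $\z$ in the direction $\eta$ is $-G(\z)(B\eta)-\na\cdot(V\eta)$ \cite{Lan}.
\item[(F3)] A Gaussian polynomial $Y$ of degree $j$, with values in a Hilbert space, satisfies $\|Y\|_{L^p}\leq p^{j/2}\|Y\|_{L^2}$ for $p\geq2$ \cite{Jan}. Hence $|Y|\leq\La\|Y\|_{L^2}$ outside an event of probability $\exp(-\e^{-c})$.
\end{itemize}

\subsection{Technical lemmas}

For an integer $j\geq2$ let $\mathfrak A^j=W^{j,\infty}+H^j$. This is an algebra, which acts on $H^\sigma$ for $|\sigma|\leq j$.

\begin{lemma}\label{DN}
\begin{enumerate}
\item One has $G(\z)=\om(D)K\om(D)$, where $K$ is a bounded analytic function of $\na\z$ in a small ball of $\mathfrak A^j$, with values in the operators on $H^\sigma$, $|\sigma|\leq j$. Its Taylor terms are multilinear multipliers with bounded symbols.
\item Given $M$, there is $r$ such that, if $\na\z$ is small in $W^{r,\infty}$, then $G(\z)-\Op(\lambda+\lambda_0)$ is bounded from $H^{-M}$ to $H^M$. Here
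\[
\lambda=\big((1+|\na\z|^2)|\xi|^2-(\na\z\cdot\xi)^2\big)^{1/2}\quad\text{for }|\xi|\geq1,
\]
$\lambda$ is smooth and positive for all $\xi$, and $\lambda_0$ is a symbol of order $0$ depending smoothly on finitely many derivatives of $\na\z$.
\end{enumerate}
All bounds are uniform in $L$.
\end{lemma}

\begin{proof}
After the change of variables $z\mapsto z+\z(x)$, the Dirichlet integral becomes $((I+Q)\na\phi,\na\phi)$ on $\mathbb T\times\R_-$, with
\[
Q=\begin{pmatrix}0&-\na\z\\-\na\z^T&|\na\z|^2\end{pmatrix}.
\]
Let $\Pi$ be the orthogonal projection onto the gradients of functions vanishing at $z=0$. Let $Jq=\na_{x,z}e^{z|D|}\om(D)^{-1}q$, with $J=0$ on constants. This is an isometry on functions of mean zero. The potential satisfies $\Pi(I+Q)\na\phi=0$ and $(I-\Pi)\na\phi=J\om(D)\psi$. Therefore
\[
K=J^*(I+Q)(I+\Pi Q)^{-1}J .
\]
The operators $J$ and $\Pi$ are operator valued Fourier multipliers in $x$, of norm one. The Neumann series gives (1).

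Their symbols are smooth in operator norm for $\xi\neq0$. A dilation of $\xi$ acts on them through a unitary dilation in $z$. So they are symbols of order $0$ away from the origin, and cutting them off near the origin changes them by smoothing operators. The operator $I+\Pi Q$ is thus elliptic, and its inverse differs from a finite parametrix by an operator of arbitrarily negative order. The principal symbol of $G$ is obtained by freezing $\na\z$, which gives $\lambda$.
\end{proof}

We call a map $\ff(u)$ \emph{regular} if it is built from $u,\na\z,B,V,F$ by sums, products, spatial derivatives and the operation $\ff\mapsto\ff'(u)F(u)$. By Lemma \ref{DN}, for each $j\geq2$ there is $j'$ such that $\ff(u)\in H^j$ is a polynomial of fixed degree in $u\in H^{j'}$, with coefficients analytic in $\na\z\in\mathfrak A^{j'}$. Its Taylor terms are multilinear multipliers in $u,\bar u$ with locally bounded symbols. Cauchy's estimates give the following.
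\begin{itemize}
\item[(R)] Suppose that $\|u\|_{H^{j'}}\leq\e^{-\kappa}$ and $\|\na\z\|_{W^{j',\infty}}\leq\e^{1/2}$. Then the derivatives of $\ff$ at $u$ are $O(\e^{-C_\ff})$. The remainder of its Taylor expansion of order $N$ at $0$ is $O(\e^{N/2-C_\ff})$, and so is the derivative of this remainder. The exponent $C_\ff$ depends only on $\ff$ and $\kappa$.
\end{itemize}
For $\ff=F$, in the variable $U$, these bounds hold from $H^4$ to $H^1$.

\begin{lemma}\label{coef}
In the variable $u$, the vector fields of $H_j$, $\widetilde H_j$ and $\chi_j$ are multilinear multipliers with symbols $O\big(\om(k)(1+k_+)^{j-2}\big)$, where $k$ is the output frequency. The function $\sT$ is invariant under rotations, homogeneous of degree $3$ and locally of class $C^{1/4}$. Moreover $|\sT|\lesssim k_+^2(|k||k_1||k_2||k_3|)^{1/4}$.
\end{lemma}

\begin{proof}
For a monomial in $b,\bar b$ let $\mathsf w=\prod|k_i|^{1/4}$. By Lemma \ref{DN}, the coefficients of $H_j$ are $O(k_+^{j-2}\mathsf w)$. We claim that those of $\chi_j$ are $O(k_+^{j-5/2}\mathsf w)$. The contracted wave vector in a Poisson bracket contributes $O(k_+^{1/2})$. The claim thus gives the bound $k_+^{j-2}\mathsf w$ for $\widetilde H_j$, and the first assertion follows on passing from $b$ to $u$.

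A coefficient $h_3$ of $H_3$ is a real combination of terms
\[
|k_1|^{1/4}(|k_2||k_3|)^{-1/4}(k_2\cdot k_3+|k_2||k_3|),\qquad k_1+k_2+k_3=0 .
\]
The last factor lies between $0$ and $\min(2|k_2||k_3|,|k_1|^2/2)$. Hence
\[
|h_3|+k_-|\na h_3|\lesssim k_-^{3/4}k_+\sim(k_-k_+)^{1/2}\mathsf w .
\]
If $\om_1\leq\om_2\leq\om_3$, then $\om_3\leq(\om_1^2+\om_2^2)^{1/2}\leq\om_2+\om_1/2$. So every three-wave divisor is at least $k_-^{1/2}/2$. The coefficients $h$ of $\chi_3$ therefore satisfy $|h|+k_-|\na h|\lesssim k_-^{1/4}k_+$. This proves the claim for $j=3$. It also shows that $h_3$ and $h$ are locally $C^{1/4}$ and vanish when $k_-=0$.

By \eqref{H34}, the coefficients of $H_4$ are real combinations of
\[
\mathsf w\,(|k_3||k_4|)^{1/2}\big(|k_1+k_3|+|k_1+k_4|-|k_3|-|k_4|\big),\qquad k_1+\dots+k_4=0 .
\]
The last factor is at most $2\min(|k_1|,|k_2|)$ in modulus. These terms are thus $O(k_-^{1/2}k_+^{3/2}\mathsf w)$. The stated properties of $\sT$ follow from the two formulas.

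A monomial of $\chi_4$ has three factors of the same kind. Label them so that $|k_1|\leq|k_2|\leq|k_3|$. The divisor is at least $\om_2/2$. In each term of $\{H_3,\chi_3\}$, the factor $h_3$ involves one of $k_1$, $k_2$, $k_1+k_2$. So the numerator is $O(\om_2k_+^{3/2}\mathsf w)$, and the claim holds for $j=4$.
\end{proof}

Let $\Gamma^\infty(k)=2\int\sT(k,k',k,k')n(k')\,dk'$. By Lemma \ref{coef},
\begin{equation}\label{Gam}
|\Gamma(k)-\Gamma^\infty(k)|\lesssim(1+|k|)^3L^{-1/4}.
\end{equation}

\begin{lemma}\label{count}
Let $\om_*$ be $\om$ or $\om+\e^2\Gamma^\infty$. For $\sigma\in\R$, $\eta>0$, $q\neq0$ and $\rho\leq R\leq3\La$,
\begin{equation}\label{sub}
\big|\{k:\ |\om_*(k)-\om_*(k')-\sigma|\leq\eta,\ k_-\leq\rho,\ k_+\leq R\}\big|\lesssim\eta\rho^{3/2}R/|q|,\qquad k'=k-q .
\end{equation}
For $1\leq\tau\leq\e^{-3}$ and any $q$, with sums restricted to $|k|,|k'|\leq2\La$,
\begin{align}
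L^{-2}\sum_{k+k'=q}\big(|\tom(k)+\tom(k')-\sigma|+\tau^{-1}\big)^{-1}&\lesssim\La^C,\label{plus}\\
L^{-2}\sum_{k-k'=q}\big(|\tom(k)-\tom(k')-\sigma|+\tau^{-1}\big)^{-1}&\lesssim\La^C\min(\tau,|q|^{-1}).\label{minus}
\end{align}
\end{lemma}

\begin{proof}
In complex notation $\Gamma^\infty(k)=2|k|^5\int\sT(1,y,1,y)n(ky)\,dy$. Differentiating $n$, we get
\[
|\p^\beta\Gamma^\infty(k)|\lesssim|k|^{1/2-|\beta|}(1+|k|)^2 .
\]
The map $\na\om$ is a homogeneous diffeomorphism of $\R^2\setminus\{0\}$, and $\e^2\La^2$ is small. Hence
\[
|\na\om_*(k)-\na\om_*(k')|\sim\mathsf g:=|k-k'|\,k_-^{-1/2}k_+^{-1}.
\]
Let $f(k)=\om_*(k)\pm\om_*(k')$ with $k\pm k'=q$, so that $|\na f|\sim\mathsf g$. Put $\mathsf r=k_-$ for the minus sign and $\mathsf r=\min(k_-,|k-k'|)$ for the plus sign. In both cases $|\na^2f|\lesssim\mathsf g/\mathsf r$.

Cover each dyadic region in $\mathsf r$ by $O(1)$ discs whose radius is a small multiple of $\mathsf r$. On each disc some fixed directional derivative of $f$ has size $\mathsf g$. The set $\{|f-\sigma|\leq\eta\}$ thus meets the disc in measure $O(\eta\mathsf r/\mathsf g)$. For the minus sign $\mathsf r/\mathsf g=k_-^{3/2}k_+/|q|$, and summation gives \eqref{sub}. For the plus sign $\mathsf r/\mathsf g\sim k_-^{3/2}$. Discarding the region $\mathsf r\leq\eta$, we get the bound $\eta\La^2(1+|\log\eta|)$ for $\eta\leq1$.

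By \eqref{Gam} and $L\geq\e^{-20}$, the phases in \eqref{plus} and \eqref{minus} differ from $f$ by $O(\e^3)$ on each lattice cell. A dyadic decomposition in $\eta\geq\tau^{-1}$ finishes the proof.
\end{proof}

\begin{lemma}\label{prod}
Let $f_1,\dots,f_j$ be polynomial fields, all stationary except possibly one. Then
\[
\nn{\mathcal B(f_1,\dots,f_j)}\lesssim\sup|\mu|\prod\nn{f_i},
\]
where the supremum is over the frequencies that occur.
\end{lemma}

\begin{proof}
Expand the Fourier coefficients in the orthogonal basis of Wick monomials in $g,\bar g$. Let $f_i^\sharp$ be obtained by replacing each coefficient by its modulus. This preserves the norm and stationarity. Any product of Wick monomials has nonnegative expectation. The left side is therefore at most $\sup|\mu|\,\nn{f_1^\sharp\cdots f_j^\sharp}$. By H\"older's inequality and (F3), $\E\prod|f_i^\sharp(x)|^2\lesssim\prod\E|f_i^\sharp(x)|^2$. For a stationary field $\E|f_i^\sharp(x)|^2=\nn{f_i}^2$. It remains to average in $x$.
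\end{proof}

\section{The approximate solution and its spectrum}\label{sec3}
\subsection{The reduction to a hierarchy of Wick moments}

We write all vector fields, and the map $\Phi$, in the variable $u$. Let $X_\nu$ be the vector field of $\widetilde H_{\nu+2}$, to which we add the linear term $v\mapsto i\Gamma v$ when $\nu=2$. Put $v^0=u(0)/\e$ and $\Phi_\alpha(v)=\alpha^{-1}\Phi(\alpha v)$. We define formal power series $v=\sum\alpha^Nv^{(N)}$ and $\bu=\sum\alpha^N\bu^{(N)}$ by
\begin{equation}\label{formal}
\p_tv+i\tom v=\sum_{\nu\geq2}\alpha^\nu X_\nu(v),\qquad v(0)=\Phi_\alpha^{-1}(v^0),\qquad\bu=\Phi_\alpha(v).
\end{equation}
The frequency $\tom$ does not depend on $\alpha$. The coefficients are stationary polynomial fields with frequencies $O(1)$, and
\begin{equation}\label{formalu}
\p_t\bu=\alpha^{-1}F(\alpha\bu)+(\alpha^2-\e^2)\Phi_\alpha'(v)(i\Gamma v),\qquad\bu(0)=v^0 .
\end{equation}

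A \emph{leg} is a pair $\ell=(\iota,\xi)$ made of a sign and a momentum $\xi\in\mathbb Z_L$. We set $v_\ell=v_\xi$ if $\iota=+$ and $v_\ell=\overline{v_{-\xi}}$ if $\iota=-$. For a list of legs $\vec\ell$, let $[v]_{\vec\ell}$ be the Wick monomial for the covariance of $v^0$. These polynomials are defined by $[v]_\emptyset=1$ and
\begin{equation}\label{wick}
v_\ell[v]_{\vec\ell}=[v]_{\ell,\vec\ell}+\sum_j\E(v^0_\ell v^0_{\ell_j})[v]_{\vec\ell\setminus j}.
\end{equation}
They are differentiated like ordinary monomials. The field $-i\tom v$ multiplies $[v]_{\vec\ell}$ by $-i\gamma(\vec\ell)$, where $\gamma(\vec\ell)=\sum\iota_j\tom(\iota_j\xi_j)$. By \eqref{shift}, $X_2$ is exactly the Wick ordered cubic term.

Differentiate $[v]_{\vec\ell}$ along a vector field of degree $\nu+1$, and expand by \eqref{wick}. In each term one leg of $\vec\ell$ is differentiated and $\so-1$ others are contracted with factors of the field. We call these $\so$ legs the \emph{outputs}. Of the other factors of the field, $\sz$ pairs are contracted with each other. The remaining $\si$ factors, the \emph{inputs}, become new legs. We add up the terms with the same $\sz$, the same output positions in the list and the same signs. The result is called a \emph{vertex}. It has the form
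\begin{equation}\label{vertex}
L^{2-\si-\so}\sum_{\rm inputs}w({\rm outputs};{\rm inputs})\,[v]_{\vec\ell\,\setminus\,{\rm outputs},\ {\rm inputs}} .
\end{equation}
The vertices of the $X_\nu$ are called \emph{dynamic}. Those of $\chi_3$ and $\chi_4$, which appear in the Lie series of $\Phi_\alpha^{\pm1}$, are called \emph{static}. For momenta at most $2\La$ they have the following properties.
\begin{itemize}
\item[(V1)] $\nu=\si+\so+2\sz-2\geq1$. Inputs and outputs have the same total momentum. In particular $(\si,\so)\neq(0,1)$.
\item[(V2)] $|w|\lesssim\La^{C\nu}$. If there is a single output, of momentum $q$, then $|w|\lesssim\La^{C\nu}|q|^{1/2}$.
\item[(V3)] A dynamic vertex has $\nu\geq2$, and $\sz=0$ if $\nu=2$.
\item[(V4)] If a dynamic vertex has $\nu=\si=\so=2$, with inputs of opposite signs and total momentum $q$, then $|w|\lesssim\La^C|q|$.
\end{itemize}
Only (V4) needs comment. The outputs also have opposite signs, so in the variables $b$ they are $b_k\bar b_{k'}$ with $k-k'=q$. Differentiating $b_k$ and contracting $\bar b_{k'}$ gives $-2i\,n(k')\sT(k,k_1,k',k_3)\bar b_{k_1}b_{k_3}$. The opposite choice gives $2i\,n(k)\sT(k',k_3,k,k_1)\bar b_{k_1}b_{k_3}$. By the symmetry of $\sT$, the sum contains the factor $n(k)-n(k')=O(|q|)$. The weights needed to return to the variable $u$ are absorbed by the bound for $\sT$ in Lemma \ref{coef}.

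We now iterate Duhamel's formula. The coefficient of $\alpha^N$ in $[v(t)]_{\vec\ell}$ or $[\bu(t)]_{\vec\ell}$ is a finite sum of \emph{diagrams}, that is, sequences of vertices with $\sum\nu=N$. Read forward in time, a diagram starts from a monomial $[v^0]_{\vec\ell_0}$. It has some static vertices, then $J\geq0$ dynamic ones, then possibly more static ones. Each vertex replaces its inputs by its outputs.

Let $\gamma_{j-1}$ and $\gamma_j$ be the values of $\gamma$ before and after the $j$th dynamic vertex. For $t\leq\tau$ and $1\leq\tau\leq\e^{-3}$, the time integral obeys
\begin{equation}\label{res}
\Big|\int_{s_0+\dots+s_J=t,\ s_j\geq0}\prod_{j=0}^Je^{-is_j\gamma_j}\Big|\lesssim\int_{|\sigma|\leq1/\e}\prod_{j=0}^J\frac{1}{|\sigma-\gamma_j|+\tau^{-1}}\,d\sigma .
\end{equation}
Indeed, for $J\geq1$ the time integral equals $\frac{e^{t/\tau}}{2\pi}\int_\R e^{-i\sigma t}\prod_j\frac{i}{\sigma-\gamma_j+i/\tau}\,d\sigma$. Since $|\gamma_j|\lesssim\La$, the region $|\sigma|>1/\e$ is dominated by the region $1/(2\e)\leq|\sigma|\leq1/\e$. The case $J=0$ is obvious.

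We shall also differentiate diagrams once with respect to a variable $v^0_\ell$ of momentum at most $\La$, keeping $\Gamma$ fixed. This variable need not lie in the support of $n$. At each stage only one leg can then have momentum beyond $O(1)$, and it is at most $\La+O(1)$. So all momenta are bounded by $2\La$.

\subsection{The moment estimates}

Let $\mathcal O,\mathcal O'$ be Taylor coefficients of Wick monomials in $v(t)$ or $\bu(t)$, with $t\leq\tau$. We consider
\[
{\rm(A)}\ \ \E\,\mathcal O,\qquad{\rm(B)}\ \ \E\,\mathcal O\mathcal O',\qquad{\rm(C)}\ \ \E\,\frac{\p\mathcal O}{\p v^0_\ell}\frac{\p\mathcal O'}{\p v^0_{\ell'}} .
\]
Legs and vertices get one of two \emph{colors}, according to the factor they belong to. Given a partition of the legs into blocks $\mathsf A$, and momenta $p=(p_{\mathsf A})$, put
\[
\Delta_p=\prod_{\mathsf A}L^{2-|\mathsf A|}\,\mathbf 1\{\xi_{\mathsf A}=p_{\mathsf A}\},\qquad\xi_{\mathsf A}=\sum_{j\in\mathsf A}\xi_j .
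\]
Each block is declared \emph{heavy} or \emph{light}. A light block must consist of one leg of each color.

\begin{lemma}\label{diag}
Let $N$ be the total order and $m$ the total number of legs. Each of the quantities {\rm(A)--(C)} is bounded by a constant times a finite sum of terms
\begin{equation}\label{maj}
\La^{C(N+1)}\tau^P\int\Delta_p\,d\mathfrak m(p),
\end{equation}
where $P\geq0$ and $\mathfrak m$ is a probability measure. If there are $h$ heavy and $l$ light blocks, then
\begin{equation}\label{Psi}
\Psi:=N+m-3P-3h-2l
\end{equation}
satisfies $\Psi\geq0$ in cases {\rm(A), (B)}, and $\Psi\geq-4$ in case {\rm(C)}.

In case {\rm(A)} all blocks are heavy and have momentum zero, and $\Psi\geq1$ for the diagrams whose first vertex is static.

In case {\rm(B)}, suppose that $[v(t)]_{\vec\ell}$ is replaced by $\int_0^te^{-\e^2(t-t')}[v(t')]_{\vec\ell}\,dt'$ in a factor. Then the bound holds with the extra factor $(\e^2+|\gamma(\vec\ell)|)^{-1}$.
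\end{lemma}

\begin{proof}
We fix the diagrams and apply \eqref{res} in each color. We then sum over the inputs of one vertex at a time, forward in time, first in one color and then in the other. We show that each partial sum has bounds of the form \eqref{maj}, independent of $\sigma$, and that $\Psi$ never decreases. During this process $N$ and $m$ denote the current order and number of legs.

\smallskip
{\bf Step 1. The initial bound.} In case (A) the initial list must be empty, and $\Psi=0$. In case (B), Wick's theorem pairs each initial leg with a leg of the other color. These pairs are light blocks, and $\Psi=0$. In case (C) there are also two legs of prescribed momentum. We make each of them a heavy block, and $\Psi=-4$.

\smallskip
{\bf Step 2. Merging.} Suppose that the inputs of the next vertex meet $\sC$ heavy blocks and $\sE$ light blocks, with $S$ legs in all. Each of these light blocks contains exactly one input. We merge their remaining legs and the outputs into one heavy block, of size $S-\si+\so$.

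Once the new legs are fixed, $\si-\sC-\sE$ input momenta are free. We normalize each free sum by $L^{-2}$. The remaining power of $L$ is
\[
(2-\si-\so)+(2\sC+2\sE-S)+2(\si-\sC-\sE)=2-(S-\si+\so),
\]
as required by the definition of $\Delta_p$. Each normalized sum costs at most $O(\La^2)$. At the $j$th dynamic vertex we include the resolvent containing $\gamma_{j-1}$. If the total cost is $\La^{C\nu}\tau^\pi$, then by (V1) the increment of $\Psi$ is
\begin{equation}\label{incr}
2\sS+3(\sC-1)-3\pi,\qquad\text{where }\ \sS=\so-1+\sz+\sE .
\end{equation}

If $\sC=0$, then $\si=\sE$ and $\nu=\sS+\sz-1$. Also $\sz<\sS$, since $(\si,\so)\neq(0,1)$. It follows that $\sS\geq2$ for a static vertex. By (V3), $\sS\geq3$ for a dynamic one.

A static vertex has $\pi=0$. So \eqref{incr} is nonnegative, and it is at least $1$ if $\sC=0$. For a dynamic vertex we may always take $\pi=1$. This suffices unless $\sC=1$ and $\sS\leq1$.

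\smallskip
{\bf Step 3. Dynamic vertices with $\sC=1$ and $\sS\leq1$.} The heavy block $\mathsf A$ contains $\si-\sE=\nu+1-\sS-\sz\geq2$ inputs. Suppose that two of them have the same sign. We fix the other free momenta and use \eqref{plus}. This gives $\pi=0$, which suffices.

Otherwise $\mathsf A$ contains exactly two inputs, of opposite signs, and $\sS=1$. Let $\mathsf A'$ be the rest of $\mathsf A$. The total momentum of the two inputs is $q=p_{\mathsf A}-\xi_{\mathsf A'}$. By \eqref{minus}, the resolvent costs $\min(\tau,|q|^{-1})$. By \eqref{incr}, it is enough to have $\pi\leq\frac12$. There are three cases.

{\it Case 1: $\nu=2$, $\so=2$.} Then $\pi=0$ by (V4).

{\it Case 2: $\nu=3$, $\sz=1$, $\so=1$.} The output has momentum $q$, and $\pi=\frac12$ by (V2).

{\it Case 3: $\nu=2$, $\so=1$, $\sE=1$.} Where $|q|\geq\tau^{-1/2}$ we have $\pi=\frac12$. Where $|q|<\tau^{-1/2}$ we pay the factor $\tau$ and choose other blocks. Let $\mathsf B$ be the light block containing the third input. Replace this input by the output, and declare the resulting block $\mathsf B'$ light.

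If $\mathsf A'$ is empty, then $\mathsf B'$ is the merged block. The increments of $(N,m,P,h,l)$ are $(2,-2,1,-1,0)$, so $\Psi$ is unchanged.

If $\mathsf A'$ is not empty, the factor of the merged block, restricted to $|q|<\tau^{-1/2}$, equals
\[
L^{-2}\sum_{|q|<\tau^{-1/2}}L^{2-|\mathsf A'|}\,\mathbf 1\{\xi_{\mathsf A'}=p_{\mathsf A}-q\}\,\mathbf 1\{\xi_{\mathsf B'}=p_{\mathsf B}+q\}.
\]
This is a superposition of factors for the heavy block $\mathsf A'$ and the light block $\mathsf B'$. Its mass is $O(\tau^{-1})$, which cancels the factor $\tau$. The increments are $(2,-2,0,0,0)$, and $\Psi$ is again unchanged.

\smallskip
{\bf Step 4. The last resolvent.} After the last dynamic vertex of a color, the resolvent containing $\gamma_J$ is still unused. Its integral in $\sigma$ costs a logarithm. For the damped time integral, \eqref{res} has the extra factor $(|\sigma|+\e^2)^{-1}$. The integral in $\sigma$ then gives a logarithm times $(\e^2+|\gamma_J|)^{-1}$. Finally, in case (A) there is no light block, so Case 3 never occurs and all block momenta remain zero.
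\end{proof}

From now on $\varrho=\e\tau^{1/3}\La^C$, with $C$ large enough. For $\tau\leq T$ we have $\varrho\leq\e^{\delta/4}$.

\begin{proposition}\label{iter}
Let $t\leq\tau=T$, and let $f$ be $v$ or $\bu$. For every $N$, and every leg $\ell$ of momentum at most $\La$,
\begin{equation}\label{iter1}
\e^N\nn{f^{(N)}(t)}\lesssim\varrho^N,\qquad\e^N\nn{\p f^{(N)}(t)/\p v^0_\ell}\lesssim T\varrho^N .
\end{equation}
Let $\mathcal B(v)$ be a bilinear multiplier in $v,\bar v$ with locally bounded symbol and with its zero mode removed. Then
\begin{equation}\label{iter2}
\e^N\nn{\textstyle\int_0^te^{-\e^2(t-t')}\mathcal B(v(t'))^{(N)}dt'}\lesssim\e^{-1}\La^C .
\end{equation}
\end{proposition}

\begin{proof}
For $m\leq4$ and any partition, $L^{-m}\sum_{\xi_1,\dots,\xi_m}\Delta_p\lesssim\La^C$. Apply Lemma \ref{diag} with one leg and order $N$ in each color. There is at least one block. So $3P\leq2N$ in case (B) and $3P\leq2N+4$ in case (C). This gives \eqref{iter1} for $N\geq1$, and the case $N=0$ is explicit.

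In \eqref{iter2} the two momenta have nonzero sum, so the product is a Wick monomial. Put $\mu=(\e^2+|\gamma|)^{-1}$. The square of the left side is bounded by averages of
\[
\e^{2N}\La^{C(N+1)}T^PL^{-4}\sum_{\xi_1+\xi_2=-\xi_3-\xi_4\neq0}\mu(\xi_1,\xi_2)\mu(\xi_3,\xi_4)\Delta_p,\qquad3P\leq2N+4-3h-2l .
\]
We omit factors $\La^C$ and distinguish three cases.
\begin{itemize}
\item If $h\geq2$, then $N\geq1$, and $\mu\leq\e^{-2}$ gives the bound $\e^{-2}\varrho^{2N-2}$.
\item If there is a single block, Lemma \ref{count} bounds the normalized sum by $L^{-2}\sum_{0<|q|\leq4\La}(1+|q|^{-2})$, which is $O(\La^C)$. The bound is then $T^{1/3}\varrho^{2N}$.
\item Otherwise there are two blocks, each with one leg of each color, and $3P\leq2N$. By the Cauchy--Schwarz inequality and Lemma \ref{count}, the normalized sum is at most $L^{-4}\sum\mu^2\leq\e^{-2}L^{-4}\sum\mu\lesssim\e^{-2}$. The bound is $\e^{-2}\varrho^{2N}$.
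\end{itemize}
In each case we obtain $O(\e^{-2}\La^C)$.
\end{proof}

\subsection{The collision integral}

Let $N_*$ be a large integer. For a formal series $f$ we write $f^a=\sum_{N\leq N_*}\e^Nf^{(N)}$. The approximate solution is
\[
u^a=\e\,\bu^a,\qquad u^a(0)=u(0).
\]

\begin{proposition}\label{spec}
If $N_*$ is large, \eqref{main2} holds with $\mathbf 1_{\mathcal G}|u_k|^2$ replaced by $|u^a_k|^2$ and with half of its right side. Here $c$ depends only on $\delta$.
\end{proposition}

\begin{proof}
Let $E_N$ be the coefficient of $\alpha^N$ in $\E|\bu_k(t)|^2-2\om(k)n(k)$. By \eqref{iter1},
\[
\E|\bu_k^a|^2=2\om(k)n(k)+\sum_{N\leq N_*}\e^NE_N+O(L^2\e^{\delta N_*/4}).
\]

{\bf Step 1. Negligible diagrams.} We use case (A) of Lemma \ref{diag}, with $m=2$ and $\tau=\max(t,1)$. Since $k\neq0$, there is a single block and $\Delta_p=1$.

If the first vertex is static, then $0\leq3P\leq N-2$. The contribution to $\e^NE_N$ is $O(\e^2\La^C)$.

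If the first vertex is dynamic, then $3\leq3P\leq N-1$. For $N\geq5$ the contribution is $O(\e^4\tau\varrho\La^C)$. For $N=4$, (V1) gives $\sum\sS=(N+m)/2=3$. So the first vertex has $\sS=3$ and $\nu=2+\sz$, while the others have $\sS=0$.

Diagrams with a single vertex add up to $t\,\E\{|u_k|^2,\widetilde H_6\}(v^0)$. This vanishes because the law of $g_k$ is invariant under rotations.

If the second vertex is static, there is one time integral, bounded by $C(|\gamma_1|+\tau^{-1})^{-1}$. This vertex has one output and at least two inputs, all in one block. By Lemma \ref{count} and (V2), as in Step 3 above, the sum over its inputs costs at most $\tau^{1/2}$. The contribution is $O(\e^4\tau^{1/2}\La^C)=O(\e^2)$.

\smallskip
{\bf Step 2. The two cubic vertices.} The remaining diagrams have two dynamic vertices with $\nu=2$. We compute them in the variables $b_k=v_k/\sqrt{2\om(k)}$. Let $Y=\E[\bar b_k\bar b_{k_1}b_{k_2}b_{k_3}]$ be the Wick moment, and $\widetilde\Omega=\tom+\tom_1-\tom_2-\tom_3$. The two vertices read
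\[
(\p_t-i\widetilde\Omega)Y=2i\alpha^2L^{-2}\sT\,\mathsf F,\qquad\p_t\E|b_k|^2=2\alpha^2L^{-2}\sum_{k_2,k_3}\sT\operatorname{Im}Y .
\]
Their contribution to $E_4$ is therefore $2\om(k)\,t\,I$, where
\[
I=4\pi L^{-4}\sum_{k_2,k_3}\sT^2\mathsf F\,\mathcal K_t(\widetilde\Omega),\qquad\mathcal K_t(y)=\frac{1-\cos ty}{\pi ty^2}.
\]

{\bf Step 3. The limit of $I$.} The function $\sT^2\mathsf F$ is $C^{1/4}$ and has compact support. The kernel $\mathcal K_t$ is $O(t)$, with derivative $O(t^2)$. Since $L^{-1/4}\leq\e^5$, we may replace the sum by an integral, and $\Gamma$ by $\Gamma^\infty$, with an error $O(\e)$.

The kernel $\mathcal K_t$ is dominated by a multiple of an average of the functions $\eta^{-1}\mathbf 1_{[-\eta,\eta]}$. We apply \eqref{sub} in the variable $k_3$, with $q=k-k_2$, and then integrate in $k_2$. This shows that $I$ and $\mathcal C(n)$ are bounded. It also shows that the region $\min(|k-k_2|,|k_1|,|k_3|)\leq2\rho$ contributes $O(\rho)$ to both. We remove this region by a smooth cutoff at scale $\rho$.

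On the rest, $|\na_{k_3}\Omega|\gtrsim\rho$. The derivatives of $\Omega$ in $k_3$ up to order three are $O(\rho^{-C})$, and $\widetilde\Omega-\Omega=O(\e^2\rho^{-C})$ in $C^2_{k_3}$. Take the phase as a local coordinate. The image of the truncated measure $\sT^2\mathsf F\,dk_3$ under $\Omega$ then has a density of norm $O(\rho^{-C})$ in $C^{1/4}$. The density for $\widetilde\Omega$ differs from it by $O(\e^{1/2}\rho^{-C})$. As $\int\mathcal K_t=1$ and $\int|y|^{1/4}\mathcal K_t\lesssim t^{-1/4}$,
\[
|I-\mathcal C(n)(k)|\lesssim\rho+\rho^{-C}(t^{-1/4}+\e^{1/2}).
\]
For $t\geq1/\e$ we choose $\rho$ as a small power of $\e$, and the right side is a positive power of $\e$. For $t\leq1/\e$ the boundedness of $I$ and $\mathcal C(n)$ suffices.
\end{proof}

\subsection{Pathwise estimates}

Let $U^a$ correspond to $u^a$, with $\psi^a$ of mean zero. The symplectic form is $\varpi(U,U')=\int(\z\psi'-\psi\z')$. In the next statement, equations for the second component are understood modulo constants.

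\begin{proposition}\label{path}
Fix integers $A$ and $d>r\geq4$, and finitely many regular maps $\ff$ with $\ff(0)=0$. If $N_*$ is large, the following holds on $[0,T]$, on an event $\mathcal G$ of probability at least $1-\exp(-\e^{-c})$.
\begin{enumerate}
\item One has $\|\p_tU^a-F(U^a)\|_{H^1}\leq\e^A$, and
\[
\|u^a-e^{-it\tom(D)}u(0)\|_{W^{d,\infty}}\leq\e^{1+\delta/5},\qquad\|u^a\|_{W^{d,\infty}}+\|\ff(u^a)\|_{W^{d,\infty}}\leq\e^{2/3}.
\]
\item Let $t_0\leq T$, and let $Z$ have mean zero, frequencies at most $\La/2$ and $\|Z\|_{L^2}=1$. There is a function $\widetilde Z(t)$ of mean zero such that
\[
\|\widetilde Z\|_{H^4}\leq\e^{-C_\kappa},\qquad\|\widetilde Z(t_0)-Z\|_{L^2}+\|\p_t\widetilde Z-F'(U^a)\widetilde Z\|_{L^2}\leq\e^A .
\]
The exponent $C_\kappa$ depends only on $\kappa$.
\item Let $X_t$ be the flow of a vector field within $\e^3$ of $V(u^a)$ in $W^{r+1,\infty}$, on an interval $[0,T']\subset[0,T]$. Then $\|\na X_t-I\|_{W^{r,\infty}}\leq\frac12$.
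\end{enumerate}
\end{proposition}

\begin{proof}
Only finitely many polynomial expressions are used below. They have at most $\e^{-O(1)}$ Fourier or matrix coefficients, whose time derivatives are $O(\e^{-O(1)})$ in mean square. We apply (F3) on a sufficiently fine net in $(t,x)$, with $\e^{-O(1)}$ points. Outside an event of probability $\exp(-\e^{-c})$, the mean square bounds below then hold uniformly in time, with an extra factor $O(\La)$. For stationary fields they also hold uniformly in $x$, together with any fixed number of derivatives. This defines $\mathcal G$.

\smallskip
{\bf Step 1. The residual.} By \eqref{iter1}, $\nn{\bu^a-\bu^{(0)}}\lesssim\varrho$, which gives the bounds for $u^a$. By Lemma \ref{prod}, the Taylor term of degree $j$ of $\ff(u^a)$ has norm $O(\e^j)$. A remainder of high order is negligible by (R).

Now truncate \eqref{formalu} at order $N_*$ and put $\alpha=\e$. The last term telescopes, because
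\[
\big((\alpha^2-\e^2)f\big)^a=-\e^{N_*+1}f^{(N_*-1)}-\e^{N_*+2}f^{(N_*)} .
\]
Next, $\e(\alpha^{-1}F(\alpha\bu))^a$ differs from the Taylor polynomial of degree $N_*+1$ of $F$, evaluated at $u^a$, by finitely many multilinear terms of total order greater than $N_*$. All these errors are $O(\varrho^{N_*})$, by \eqref{iter1} and Lemma \ref{prod}. With (R), this proves (1).

\smallskip
{\bf Step 2. The linearized flow.} Let $S(t)=\sum\alpha^NS^{(N)}(t)$ be the derivative of $\bu(t)$ with respect to $v^0$. Write $\mathbf 1_\La$ for the projection on $|k|\leq\La$. Each real linear operator $S^{(N)}$ changes $|k|$ by $O(1)$. Summing \eqref{iter1} over the $O(L^2\La^2)$ legs, we get
\[
\e^N\|S^{(N)}\mathbf 1_\La\|_{L^2\to H^4}\lesssim\e^{-C_\kappa}\varrho^N .
\]
Passing between $u$ and $U$ costs only fixed powers of $L$ and $\La$. Differentiate \eqref{formalu} with respect to $v^0$ and repeat Step 1. One factor is now not stationary, as Lemma \ref{prod} allows. The symbols of degree $\nu+1$ are $O(\La^{C\nu})$, and these powers are absorbed in $\varrho^\nu$. Thus
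\[
\|(\p_t-F'(U^a))S^a\mathbf 1_\La\|_{L^2\to L^2}\lesssim\e^{-C_\kappa}\varrho^{N_*}.
\]

The equation in \eqref{formal} is Hamiltonian and $\Phi_\alpha$ is symplectic. Hence $SS^\dagger=I$ as formal series, where $\dagger$ is the adjoint for $\varpi$. The operator $S^aS^{a\dagger}-I$ therefore contains only terms of order greater than $N_*$. Since $S^{(N)\dagger}\mathbf 1_{\La/2}=(\mathbf 1_{\La/2}S^{(N)}\mathbf 1_\La)^\dagger$, we obtain
\[
\|(S^aS^{a\dagger}-I)\mathbf 1_{\La/2}\|_{L^2\to L^2}\lesssim\e^{-C_\kappa}\varrho^{N_*}.
\]
Then (2) holds with $\widetilde Z(t)=S^a(t)S^a(t_0)^\dagger Z$.

\smallskip
{\bf Step 3. The surface flow.} In this step $O(\cdot)$ is meant in $W^{r+1,\infty}$, up to a factor $\La^C$. The bounds for $W$, $W'$ and $\mathcal Q$ below hold with any fixed number of derivatives.

Put $W=\e\na|D|^{-1}\operatorname{Re}v^a=O(\e)$. By \eqref{formal},
\[
\p_tW=\e\na\om(D)^{-1}\operatorname{Im}v^a+O(\e^3),
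\]
and the first term is the linear part of $V$. Also $u^a$ is the Taylor polynomial of degree two of $\Phi$, evaluated at $\e v^a$, up to $O(\e^3)$. Hence
\[
V(u^a)-\p_tW+W\cdot\na\p_tW=\mathcal Q+O(\e^3),
\]
where $\mathcal Q=O(\e^2)$ is a real bilinear expression in $\e v^a$ and its conjugate. Let $\overline{\mathcal Q}(t)$ be its spatial mean, and
\[
W'=\int_0^te^{-\e^2(t-t')}(\mathcal Q-\overline{\mathcal Q})(t')\,dt' .
\]
By \eqref{iter2} we have $W'=O(\e)$, the terms of order greater than $N_*$ being negligible. Therefore $\p_tW'=\mathcal Q-\overline{\mathcal Q}+O(\e^3)$.

Write a trajectory as $x=y+W(t,y)$. Taylor's formula gives $\dot y=\mathcal Q(t,y)+O(\e^3)$. Then write $y=y'+W'(t,y')$, which gives $\dot y'=\overline{\mathcal Q}(t)+O(\e^3)$. The gradient of this last field is $O(\e^3)$ in $W^{r,\infty}$, and $\e^3\La^CT\leq\e^{\delta/2}$. Gronwall's inequality proves (3).
\end{proof}

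\section{Proof of Theorem \ref{main}}\label{sec4}
\subsection{The reduction of the linearized system}

Let $U$ be a smooth solution of \eqref{WW}, and $\cM=\p_t-F'(U)$. Alinhac's good unknown for a perturbation $\dot U$ is $\sP\dot U$. Differentiating \eqref{WW} and using (F2), one finds as in \cite{Lan} that
\begin{equation}\label{conj}
\sP\cM=\cL\sP,\qquad\sP=\begin{pmatrix}1&0\\-B&1\end{pmatrix},\qquad
\cL\binom\eta\varphi=\binom{\p_t\eta+\na\cdot(V\eta)-G(\z)\varphi}{\p_t\varphi+V\cdot\na\varphi+\fa\eta}.
\end{equation}
For $Y=(\eta,\varphi)$ we set $|Y|_\sigma=\|\eta\|_{H^{\sigma-1/4}}+\|\varphi\|_{H^{\sigma+1/4}}$.

\subsection{Symmetrization with good unknowns}

The next estimate is deterministic, and its constant does not depend on the length of the time interval.

\begin{proposition}\label{sym}
For every integer $M\geq1$ there are $r$ and $c_0>0$ with the following property. Assume that, on an interval $[0,T']$,
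\begin{equation}\label{small}
\sum_{j\leq r}\|\p_t^j(\na\z,V,B,\fa-1)\|_{W^{r,\infty}}\leq c_0 .
\end{equation}
Then every smooth $Y$ satisfies
\begin{equation}\label{symest}
\sup_{[0,T']}|Y|_0\lesssim|Y(0)|_0+(1+T')\sup_{[0,T']}\big(|Y|_{-M}+|\cL Y|_0\big).
\end{equation}
\end{proposition}

\begin{proof}
We allow $Y$ to be complex. The orders of operators acting on $Y$ refer to the scale $|\cdot|_\sigma$. We use finitely many steps of the symbolic calculus, so all constants are controlled by \eqref{small} when $r$ is large.

\smallskip
{\bf Step 1. Good unknowns.} With $p=(\fa/\lambda)^{1/4}$ and $\varsigma=(\fa\lambda)^{1/2}$, set
\[
z_\pm=\Op(p)\eta\pm i\Op(p^{-1})\varphi .
\]
This change of unknowns is elliptic. By Lemma \ref{DN}(2), modulo an operator of order $-M$, it turns $\cL$ into
\[
\p_t+V\cdot\na+i\begin{pmatrix}\Op(\varsigma)&0\\0&-\Op(\varsigma)\end{pmatrix}+\Op(\mu),
\]
where $\mu$ is a matrix symbol of order $0$.

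Suppose that its off-diagonal entries $\mu_{\pm\mp}$ have order $-j/2$. We replace $z_\pm$ by
\[
z_\pm\pm\Op\Big(\frac{\mu_{\pm\mp}}{2i\varsigma}\Big)z_\mp .
\]
The correction has order $-(j+1)/2$. Its commutator with the term of order $\frac12$ cancels $\mu_{\pm\mp}$ to leading order. Its commutator with the scalar operator $\p_t+V\cdot\na$ has order $-(j+1)/2$, and so do all the other new terms. After $2M$ such steps the system is diagonal modulo order $-M$.

Let $\mathcal PY=(z_+,z_-)$ be the final unknowns. Let $\mathcal P'$ be a parametrix of $\mathcal P$ of sufficiently high order, and let $\pi_\pm$ be the two coordinate projections. Then $\mathcal R_\pm=\mathcal P'\pi_\pm\mathcal P$ has order $0$, and $[\cL,\mathcal R_\pm]$ has order $-M$.

\smallskip
{\bf Step 2. The energy functional.} Let $\mathfrak q(Y)=4\operatorname{Im}\int\eta\bar\varphi$. Since $G(\z)$ is symmetric and $V,\fa$ are real, an integration by parts gives
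\[
\Big|\frac d{dt}\mathfrak q(Y)\Big|\lesssim|\cL Y|_0|Y|_0 .
\]
The functional $\mathcal E=\mathfrak q(\mathcal R_+Y)-\mathfrak q(\mathcal R_-Y)$ therefore satisfies
\[
\Big|\frac{d\mathcal E}{dt}\Big|\lesssim\big(|Y|_{-M}+|\cL Y|_0\big)|Y|_0 .
\]
On the other hand, the principal symbol of $\mathcal P$ shows that
\[
\mathfrak q(Y)=\|z_+\|_{L^2}^2-\|z_-\|_{L^2}^2+O(|Y|_{-1/2}|Y|_0).
\]
Applying this to $\mathcal R_\pm Y$, we get $\mathcal E=\|\mathcal PY\|_{L^2}^2+O(|Y|_{-1/2}|Y|_0)$. By ellipticity and interpolation, $\mathcal E+C_M|Y|_{-M}^2\sim|Y|_0^2$ for some $C_M$. Integration in time yields \eqref{symest}.
\end{proof}

\subsection{The proof of Theorem \ref{main}}

\subsubsection{Ansatz for the continuity argument}
We choose the parameters in the following order.
\begin{itemize}
\item We fix $M$ such that $T\La^{1/2-M}\leq\e$, and then $r\geq M+10$ as in Proposition \ref{sym}.
\item Along a solution, the quantities in \eqref{small} are regular maps $\ff(u)$ vanishing at $0$. We fix $d\geq\max(20,s+4,d_0+1,r+4)$ so large that (R) holds for them from $H^{d-2}$ to $H^{r+3}$.
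\item We then choose $A_0$, next $A$, and finally $N_*$ as in Propositions \ref{spec} and \ref{path}.
\end{itemize}

We work on $\mathcal G$. Let $U$ be the solution given by (F1), and let $R$ be $U-U^a$ with its mean removed. Then $R(0)=0$. Our ansatz is
\begin{equation}\label{ansatz}
\sup_{[0,T']}\|R\|_{H^{d-1}}\leq\e^{A_0},\qquad T'\leq T .
\end{equation}
For $A_0$ large, (R) and Proposition \ref{path}(1) then imply \eqref{small}. They also show that Proposition \ref{path}(3) applies to $V(u)$.

\begin{proposition}\label{apriori}
There is $C_1$, independent of $A_0$, $A$ and $N_*$, such that for $A_0\geq C_1$ the ansatz \eqref{ansatz} implies
\begin{align}
\sup_{[0,T']}\|R\|_{H^{d-1/4}}&\leq\e^{-C_1},\label{high}\\
\sup_{[0,T']}\|R\|_{H^{-1/4}}&\leq\e^{-C_1}\Big(\e^A+\sup_{[0,T']}\|R\|_{H^4}^2\Big).\label{low}
\end{align}
\end{proposition}

Let us first deduce the theorem. Take $A_0\geq\max(C_1+1,\kappa+10)$. We have $\|R\|_{H^4}^2\leq\|R\|_{H^{-1/4}}\|R\|_{H^9}$. So \eqref{ansatz} and \eqref{low} give $\|R\|_{H^{-1/4}}\leq2\e^{A-C_1}$. Interpolation with \eqref{high} yields
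\[
\|R\|_{H^{d-1}}\leq2\e^{3A/(4d)-C_1}.
\]
For $A$ large this improves \eqref{ansatz} by a factor two. By continuity and (F1), the solution exists on $[0,T]$ and satisfies \eqref{ansatz} there. Then \eqref{main1} follows from Proposition \ref{path}(1).

On $\mathcal G$ we have $|u_k-u_k^a|\lesssim\e^{A_0}$ and $|u_k^a|\leq L$. By (F3) and the Cauchy--Schwarz inequality, $\E[\mathbf 1_{\mathcal G^c}|u_k^a|^2]$ is smaller than any power of $\e$. Hence
\[
\E[\mathbf 1_{\mathcal G}|u_k|^2]=\E|u_k^a|^2+O(\e^{10}),
\]
and \eqref{main2} follows from Proposition \ref{spec}. It remains to prove Proposition \ref{apriori}.

\subsubsection{The a priori energy estimates}

\begin{proof}[Proof of Proposition \ref{apriori}]
Here the exponents in $\e^{-C}$ depend only on $\kappa$ and $d$. By \eqref{ansatz}, $\|U\|_{H^{d-1}}\leq\e^{-\kappa}$, where the mean of $\psi$ is omitted from all norms of $U$.

\smallskip
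{\bf Step 1. Equations for the highest derivatives.} For $I=(j_1,\dots,j_d)\in\{1,2\}^d$ write $\p_I=\p_{j_1}\cdots\p_{j_d}$. Let $I_\nu$ be $I$ without its $\nu$th entry. Define
\[
Y_I=\sP\p_IU+\sum_{\nu=1}^d(\p_{j_\nu}\sP)\p_{I_\nu}U,\qquad\fh=\sum_I|Y_I|_0,\qquad\fl=\|U\|_{H^{d-3/4}} .
\]
The tensor $Y_I$ is symmetric. Directly from the definitions,
\begin{equation}\label{compare}
\|U\|_{H^{d-1/4}}\lesssim\fh+\fl,\qquad|Y_I|_{-1}+|\sP\p_{I_\nu}U|_0+|\p_j(\sP\p_{I_\nu}U)-Y_{(I_\nu,j)}|_0\lesssim\fl .
\end{equation}

We apply $\p_I$ to $\p_tU=F(U)$ and use the chain rule, $F$ being invariant under translations. Consider first the terms in which every argument carries at most $d-5$ derivatives. By (R) they are $O(\e^{-C})$ in $H^1$.

The other terms are $F'(U)\p_IU$ and the $j$-fold commutators of $F'(U)$ with derivatives, $1\leq j\leq4$, applied to derivatives of $U$ of order $d-j$. By \eqref{conj}, Lemma \ref{DN} and \eqref{small}, these commutators are bounded from $H^{5/4}$ to $H^{1/4}$. The terms with $j\geq2$ are thus $O(\fl)$ in $H^{1/4}$. The same argument applies to $\p_{I_\nu}$, where the terms with $j=1$ are also $O(\fl)$. Therefore
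\[
\Big\|\cM\p_IU+\sum_\nu[\p_{j_\nu},\cM]\p_{I_\nu}U\Big\|_{H^{1/4}}+\sum_\nu\|\cM\p_{I_\nu}U\|_{H^{1/4}}\lesssim\e^{-C}+\fl .
\]
Commuting \eqref{conj} with $\p_{j_\nu}$, we find the identity
\[
\cL Y_I+\sum_\nu[\p_{j_\nu},\cL]\sP\p_{I_\nu}U
=\sP\Big(\cM\p_IU+\sum_\nu[\p_{j_\nu},\cM]\p_{I_\nu}U\Big)+\sum_\nu(\p_{j_\nu}\sP)\cM\p_{I_\nu}U .
\]
The operator $[\p_j,\cL]-\p_jV\cdot\na$ is bounded from $|\cdot|_{1/2}$ to $|\cdot|_0$. By \eqref{compare} and interpolation, $|\sP\p_{I_\nu}U|_{1/2}\lesssim\fl+\sqrt{\fl\fh}$. We conclude that
\begin{equation}\label{top}
\Big|\cL Y_I+\sum_{\nu,j}(\p_{j_\nu}V_j)Y_{(I_\nu,j)}\Big|_0\lesssim\e^{-C}+\fl+\sqrt{\fl\fh}.
\end{equation}

\smallskip
{\bf Step 2. The highest order energy estimate.} Let $X_t$ be the flow of $V$, and let $E^1,E^2$ be the columns of $\na X_t\circ X_t^{-1}$. They solve
\[
(\p_t+V\cdot\na)E=E\cdot\na V .
\]
By Proposition \ref{path}(3), this frame and its inverse are bounded in $W^{r,\infty}$. For $I'=(j_1',\dots,j_d')$ put
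\[
\widetilde Y^{I'}=\sum_IE^{j_1'}_{j_1}\cdots E^{j_d'}_{j_d}\,Y_I ,
\]
so that $\sum_{I'}|\widetilde Y^{I'}|_0\sim\fh$. For a function $f$,
\[
[\cL,f]Y=(\p_tf+V\cdot\na f)Y-\big([G(\z),f]\varphi,\,0\big).
\]
When $f$ is the product of the $E$'s, the first term cancels the sum in \eqref{top}. By Lemma \ref{DN}(2), $[G(\z),f]$ has order $0$. So the second term is bounded by $|Y_I|_{-1/2}\lesssim\sqrt{\fl\fh}$.

We now apply Proposition \ref{sym} to $\widetilde Y^{I'}$. With suprema over $[0,T']$, this gives
\[
\sup\fh\lesssim\e^{-C}+\e^{-3}\sup\big(\fl+\sqrt{\fl\fh}\big),\qquad\text{hence}\qquad\sup\fh\lesssim\e^{-C}+\e^{-6}\sup\fl .
\]
Finally we use \eqref{compare} and $\fl\leq\|U\|_{H^{d-1}}^{2/3}\|U\|_{H^{d-1/4}}^{1/3}$. We obtain $\|U\|_{H^{d-1/4}}\lesssim\e^{-C}$, which proves \eqref{high}.

\smallskip
{\bf Step 3. The low frequencies.} By (R) and Proposition \ref{path}(1), we have $\cM R=f$ modulo a constant in the second component, with
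\[
\|f\|_{H^1}\lesssim\e^{-C}\mathfrak e,\qquad\mathfrak e=\e^A+\sup\|R\|_{H^4}^2 .
\]
Take $t_0\leq T'$, and $Z,\widetilde Z$ as in Proposition \ref{path}(2). By (R),
\[
\|\cM\widetilde Z\|_{L^2}\lesssim\e^A+\e^{-C}\|R\|_{H^4}
\]
modulo constants. Constants do not contribute to $\varpi$, since the first components have mean zero. The field $F$ is Hamiltonian and $R(0)=0$, so
\[
\varpi\big(R(t_0),\widetilde Z(t_0)\big)=\int_0^{t_0}\Big(\varpi(f,\widetilde Z)+\varpi(R,\cM\widetilde Z)\Big)dt .
\]
As $Z$ is arbitrary, it follows that
\begin{equation}\label{lowfreq}
\sup\|\mathbf 1_{\La/2}R\|_{L^2}\lesssim\e^{-C}\mathfrak e .
\end{equation}

\smallskip
{\bf Step 4. The lower order energy estimate.} Let $Y=(\eta,\varphi)$ be $\sP R$ with its mean removed. Then $\|R\|_{H^{-1/4}}\lesssim|Y|_0$. By \eqref{conj}, $\cL Y=\sP f+(0,c(t))$. Taking means, $c(t)$ is the mean of $V\cdot\na\varphi+\fa\eta-(\sP f)_2$. Hence
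\[
|\cL Y|_0\lesssim\|f\|_{H^1}+|Y|_{-M}.
\]
By \eqref{lowfreq},
\[
|Y|_{-M}\lesssim\|R\|_{H^{1/4-M}}\lesssim\e^{-C}\mathfrak e+\La^{1/2-M}|Y|_0 .
\]
We insert these two bounds in \eqref{symest}. Since $T\La^{1/2-M}\leq\e$, the last term is absorbed by the left side. This proves \eqref{low} and completes the proof of Theorem \ref{main}.
\end{proof}

\section{Final remarks}

The time $\e^{-3}$ has a simple heuristic meaning. The spectrum changes by the relative amount $\e^4t$. Through \eqref{shift}, this moves the phases by $\e^6t^2$. One therefore does not expect \eqref{main1} to hold beyond $\e^{-3}$ with a frequency that is independent of time.

Proposition \ref{sym} has no such restriction, so the obstacles to longer times lie in Section \ref{sec3}. We leave open the derivation of Hasselmann's equation on times of order $\e^{-4}$. We also leave open the case of finite depth, where triads of long waves are almost resonant.

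\end{document}
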